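# A theorem of the base for local rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that line bundles on the punctured spectrum of any complete Noetherian local ring with algebraically closed residue field form a finitely generated group modulo algebraic equivalence. This solves Kollár's problem on local Néron–Severi groups. It follows that the punctured spectrum of any Noetherian local ring of depth at least 3 has finitely generated Picard group. It also follows that excellent $F$-rational local rings have finitely generated class groups, which answers a question of Polstra. The proof starts from a finite generation argument that Milne used for Weil-étale cohomology.

## 1. Introduction

Let $(R,\mathfrak m,k)$ be a Noetherian local ring and $U=\operatorname{Spec}R\setminus\{\mathfrak m\}$. For an $R$-scheme $T$ and an $R$-algebra $C$, write $T_C$ for the base change.

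Suppose that $R$ is complete and $k$ is algebraically closed. Let $\operatorname{Pic}^0(U)\subset\operatorname{Pic}(U)$ be the subgroup generated by the classes $\sigma_1^*\mathcal L\otimes\sigma_0^*\mathcal L^{-1}$, where

- $S$ is a smooth $R$-algebra and $\mathcal L\in\operatorname{Pic}(U_S)$;
- $\sigma_0,\sigma_1:S\to R$ are sections meeting the same connected component of $\operatorname{Spec}S/\mathfrak mS$.

Put $\operatorname{NS}(U)=\operatorname{Pic}(U)/\operatorname{Pic}^0(U)$. This definition needs neither a coefficient field nor a Picard scheme.

**Theorem A.** *For every complete Noetherian local ring with algebraically closed residue field, $\operatorname{NS}(U)$ is finitely generated.*

**Theorem B.** *Let $k$ be algebraically closed and let $R$ be a Noetherian local $k$-algebra with residue field $k$. Assume that $\operatorname{depth}R\ge2$ and that $H^2_{\mathfrak m}(R)$ has finite length, so that Boutot's local Picard scheme exists [Bo]. Then its group of components is finitely generated.*

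*In particular, Kollár's group $\operatorname{NS}^{\rm loc}(x,X)$ is finitely generated for every closed point $x$ of an $S_2$ scheme $X$ of finite type over a field and of pure dimension at least 3.*

**Theorem C.** *For every Noetherian local ring of depth at least 3, $\operatorname{Pic}(U)$ is finitely generated.*

**Theorem D.** *Let $R$ be an excellent normal Cohen–Macaulay local domain. Then $\operatorname{Cl}(R)$ is finitely generated if and only if $\operatorname{Cl}(R_{\mathfrak p})$ is finitely generated for all primes $\mathfrak p$ of height 2. This holds if $R$ has rational singularities in codimension 2, and in particular if $R$ is $F$-rational.*

Theorems A, C and D include mixed characteristic.

### Previous results

Boutot [Bo] proved finite generation of the local Néron–Severi group for normal singularities over a field that admit suitable resolutions. For the algebraic singularities in Theorem B, finite generation was known in characteristic 0, and for normal $X$ by Boutot's method together with de Jong's alterations. For non-normal $X$ in characteristic $p$ it was known only modulo $p$-primary torsion. Kollár surveys these results in [Ko], and in §12 he calls finite generation "the main unsolved problem". Theorem C was known in the corresponding cases; see also Dao–Takagi [DT] for characteristic 0.

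Kawamata [Ka] showed that class groups of complex rational singularities have finite rank. Polstra [Pol] proved that the torsion subgroup is finite for $F$-finite strongly $F$-regular local rings, and [CLMST] gives a mixed characteristic analogue. Polstra asked [Pol, Question 1] whether the rank is finite for $F$-finite $F$-rational local rings, and whether the group is finitely generated for strongly $F$-regular ones. Carvajal-Rojas and Stäbler [CS] answered this in dimension 3 with perfect residue field. Theorem D answers both parts in general.

### Method

Milne's key observation [Mi, Proposition 6] is that finiteness modulo one prime makes the part of a group detected by integer-valued pairings finitely generated. He applies it to Weil-étale motivic cohomology, and then removes the undetected part by a separate argument.

We follow this plan for $\operatorname{Pic}(U)$. Milne's observation and Gabber's finiteness theorem handle the detected part. The main new work is to show that the undetected part is a *bounded family* (Theorem 8). Boundedness excludes the infinite discrete $p$-groups left open in [Ko].

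The Lefschetz arguments below follow [SGA2, XI] and [BdJ]. The reduction along conductors and nilpotents is in the spirit of [SGA6, XII]. The completed ultrapower in §3 is Schoutens's catapower [Sc].

## 2. Preliminaries

Until the end of §6, $R$ is complete and $k$ is algebraically closed. Fix generators $x_j$ of $\mathfrak m$. A finite $R$-algebra is a product of rings of the same kind, and we apply results to it factor by factor. The dimension of a prime $\mathfrak p$ means $\dim R/\mathfrak p$, so the closed points of $U$ are the primes of dimension 1.

We use the following theorems.

**(G) Gabber** [ILO, XIII]. If $T$ is of finite type over an excellent strictly henselian local ring in which the prime $\ell$ is invertible, then the groups $H^q_{\text{ét}}(T,\mu_\ell)$ are finite.

**(CP) Cossart–Piltant** [CP]. A reduced separated excellent Noetherian scheme of dimension at most 3 has a proper resolution that is an isomorphism over the regular locus. By [RG, 5.7.12], the resolution is dominated by a blow-up centred in the singular locus.

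**(K) Fujita–Keeler** [Ke, Theorem 1.5]. Let $Y$ be projective over $R$, with $\mathcal O(1)$ very ample. There is $n_1$ such that $H^q(Y,M(n))=0$ for all $q>0$, all $n\ge n_1$, and all line bundles $M$ that are nef on the closed fibre. By Castelnuovo–Mumford regularity, one twist $M(n)$ is globally generated for all such $M$.

**(P) André and Popescu** [An], [Pop]. A flat local map $R\to R'$ of complete Noetherian local rings is regular if $R'/\mathfrak mR'$ is a separable field extension of $k$. In that case $R'$ is a filtered colimit of smooth $R$-algebras.

**(Fin) Grothendieck** [SGA2, VIII.2.3]. Let $N$ be a finitely generated $R$-module and $Z\subset\operatorname{Spec}R$ closed. Then $H^q_Z(N)$ is finitely generated for $q\le n$ provided that
$$\operatorname{depth}N_{\mathfrak p}+\operatorname{codim}(Z\cap V(\mathfrak p),V(\mathfrak p))>n\quad\text{for all }\mathfrak p\notin Z.$$

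**(M) Milnor patching** [Mr, §2]. Suppose that rings $A\subset A_1$ share an ideal $\mathfrak c$. A line bundle on $A$ is equivalent to a pair of line bundles on $A_1$ and $A/\mathfrak c$, together with an isomorphism between them over $A_1/\mathfrak c$.

For a square-zero ideal sheaf $\mathcal I$, the obstruction to lifting a line bundle modulo $\mathcal I$ lies in $H^2(\mathcal I)$. Two lifts differ by a bundle $\exp\alpha$ with cocycle $1+\alpha$, where $\alpha\in H^1(\mathcal I)$.

For an abelian group $N$, put
$$\operatorname{rad}N=\bigcap_{\varphi:N\to\mathbb Z}\ker\varphi .$$
Every homomorphism $N\to N'$ maps $\operatorname{rad}N$ into $\operatorname{rad}N'$. The radical of a finitely generated group is finite.

**Lemma 1 (Milne's argument).** *If $N/\ell N$ is finite for some prime $\ell$, then $N/\operatorname{rad}N$ is free of finite rank. This applies to $N=\operatorname{Pic}(T)$ for $T$ as in* (G).

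*Proof.* Let $y_1,\dots,y_r$ generate $N/\ell N$. If $\varphi:N\to\mathbb Z$ kills them, then $\varphi(N)=\ell\varphi(N)$, so $\varphi=0$. Thus $\operatorname{Hom}(N,\mathbb Z)$ embeds in $\mathbb Z^r$, and $N/\operatorname{rad}N$ embeds in its dual. For the last claim, the Kummer sequence embeds $\operatorname{Pic}(T)/\ell$ in $H^2_{\text{ét}}(T,\mu_\ell)$. ∎

## 3. Bounded families

For a set $\Omega$, let $\mathcal R=R^\Omega$. This ring is flat over $R$, and $N\otimes\mathcal R=N^\Omega$ for finitely generated $N$. Taking unions gives, for every $R$-module $N$,
$$N\otimes_R\mathcal R=\{(n_i)\in N^\Omega:\text{ the }n_i\text{ lie in one finitely generated submodule}\}.\tag{1}$$
By flat base change, (1) describes the cohomology over $\mathcal R$ of any coherent sheaf on an $R$-scheme $T$ of finite type.

The *members* $\mathcal L_i$ of a line bundle $\mathcal L$ on $T_{\mathcal R}$ are its pullbacks along the projections $\mathcal R\to R$. A family $(L_i)_{i\in\Omega}$ of line bundles on $T$ is **bounded** if $L_i\cong\mathcal L_i$ for some such $\mathcal L$. A subset of $\operatorname{Pic}(T)$ is regarded as a family indexed by itself.

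Boundedness is preserved by pullbacks, subsets, translates and finite unions. If $T$ is a scheme over a finite $R$-algebra $A$, then boundedness over $A$ and over $R$ agree, by (1).

**Lemma 2.** *For any $R$-algebra $C$, the line bundles on $U_C$ are exactly the images of matrices $e\in M_N(C)$, $N\ge1$, whose $2\times2$ minors vanish and whose entries generate an ideal containing $\mathfrak m^NC$.*

*Proof.* The image of such a matrix is a line subbundle on $U_C$, compatibly with base change.

Conversely, $U_C$ is quasi-affine, so $L$ and $L^{-1}$ are generated by finitely many sections $s_a$ and $t_b$. Then $L$ is the image of the matrix $(s_at_b)$. The kernel and cokernel of $C\to H^0(U_C,\mathcal O)$ are $\mathfrak m$-power torsion. Replacing the $s_a$ by all the $x_j^ns_a$ for large $n$, we may lift the entries to $C$. Doing so again makes the minors vanish in $C$. Finally, enlarge $N$ by adding zero rows and columns. ∎

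Let $\mathcal B_N\subset\operatorname{Pic}(U)$ be the set of classes given by such $N\times N$ matrices over $R$. These sets increase with $N$. Lemma 2 for $C=\mathcal R$ shows that *a subset of $\operatorname{Pic}(U)$ is bounded if and only if it lies in some $\mathcal B_N$.*

**Lemma 3.** *Let $T$ be quasi-projective over a Noetherian ring $A$, with $\mathcal O(1)$ ample and all $H^0(T,\mathcal O(a))$ finitely generated. For every line bundle $\mathcal M$ on $T_{A^\Omega}$,*
$$H^0(T_{A^\Omega},\mathcal M)=\prod_iH^0(T,\mathcal M_i).$$
*Hence any family of isomorphisms between the members of two line bundles comes from a unique isomorphism of those bundles.*

*Proof.* Dualizing a presentation of $\mathcal M^{-1}$ gives a sequence $0\to\mathcal M\to\mathcal O(a)^r\to\mathcal O(b)^s$ that stays exact after any base change. The formula holds for the last two terms by flat base change, so it holds for $\mathcal M$. ∎

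The lemma applies to projective $T$. By (Fin), it also applies to $U_G$ for any finite $R$-algebra $G$ with no associated prime of dimension 1.

**Lemma 4.** *Let $Y$ be proper over a Noetherian local ring $A$. Let $E$ be an effective Cartier divisor whose support is the closed fibre, with $\mathcal O(1):=\mathcal O(-E)$ ample. There is $n_0\ge1$ such that, for every flat local map of local rings $A\to C$, every line bundle $M$ on $Y_C$ that is trivial on $(n_0E)_C$ is trivial.*

*Proof.* Choose $n_0$ with $H^1(E,\mathcal O(n))=0$ for $n\ge n_0$. By flat base change, $H^1(M(n+1))\to H^1(M(n))$ is surjective for $n\ge n_0$.

Also $H^1(M(n))=0$ for large $n$, even if $C$ is not Noetherian. Indeed, $M$ has a left resolution by finite sums of twists of $\mathcal O$. Serre vanishing holds for these by flat base change, and the cohomological dimension is finite.

So $H^1(M(n_0))=0$, and a trivialization on $(n_0E)_C$ lifts to a section of $M$. Its zero locus misses the closed fibre, so it is empty by properness. ∎

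Now take $\Omega=\mathbb N$ and fix a non-principal ultrafilter. The words "almost all" refer to this ultrafilter. Let $R'$ be the $\mathfrak m$-adic completion of the ultrapower of $R$. There is a natural map $\mathcal R\to R'$, and $R'/\mathfrak m^nR'$ is the ultrapower of $R/\mathfrak m^n$.

The ring $R'$ is complete local with finitely generated maximal ideal $\mathfrak mR'$, so it is Noetherian. Its residue field is algebraically closed. It is flat over $R$ by the local criterion, so (P) applies. The construction commutes with passing to quotients of $R$.

**Lemma 5.**

(a) *If $\mathcal L\in\operatorname{Pic}(U_{\mathcal R})$ is trivial on $U_{R'}$, then almost all $\mathcal L_i$ are trivial.*

(b) *For every $L'\in\operatorname{Pic}(U_{R'})$ there are a smooth $R$-algebra $S$, a bundle $\mathcal N\in\operatorname{Pic}(U_S)$ and an $R$-algebra map $\sigma:S\to\mathcal R$ such that $\sigma^*\mathcal N$ pulls back to $L'$.*

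*Proof.* (a) Choose sections $s_a,t_b$ as in Lemma 2, with $s_at_b=e_{ab}\in\mathcal R$. Let $\theta$ trivialize $\mathcal L$ on $U_{R'}$. Clearing denominators gives $N$ and $c_{ja},c'_{lb}\in R'$ such that
$$\sum_ac_{ja}s_a=x_j^N\theta,\qquad\sum_bc'_{lb}t_b=x_l^N\theta^{-1}.$$
After increasing $N$, the identity $\sum c_{ja}c'_{lb}e_{ab}=(x_jx_l)^N$ holds in $R'$.

Let $Y$ be the blow-up of $\mathfrak m$, with exceptional divisor $E$, and take $n_0$ from Lemma 4. Lift the $c_{ja}$ and $c'_{lb}$ to $\mathcal R$ modulo $\mathfrak m^{2N+n_0}$. For almost all $i$ we obtain sections $u_j$ of $\mathcal L_i$ and $v_l$ of $\mathcal L_i^{-1}$ with
$$u_jv_l\in(x_jx_l)^N+\mathfrak m^{2N+n_0}.$$

Let $Y_j$ be the chart on which $x_j$ generates $\mathfrak m\mathcal O_Y$. The function $g_{jl}=u_jv_l/(x_jx_l)^N$ is regular on $Y_j\cap Y_l$ and equals 1 on $n_0E$. Shrink $Y_j$ to the locus where $g_{jj}$ is invertible. The $Y_j$ still cover $E$.

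Now $u_j/x_j^N$ generates $\mathcal L_i$ on $Y_j\cap U$, and the ratios of these generators are the units $g_{jl}/g_{ll}$. They extend $\mathcal L_i$ to a line bundle on $Y$ that is trivial on $n_0E$. By Lemma 4 this bundle is trivial.

(b) By (P) and Lemma 2, $L'=\varphi^*\mathcal N$ for some smooth $S$ and some $\varphi:S\to R'$. It suffices to lift $\varphi$ to $\mathcal R$.

Since $S$ is finitely presented, $\varphi$ modulo $\mathfrak m^n$ is induced by maps $\sigma_{i,n}:S\to R/\mathfrak m^n$, defined for $i$ in a set $J_n$ of the ultrafilter. Shrink the $J_n$ so that they decrease, have empty intersection, and $\sigma_{i,n}$ lifts $\sigma_{i,n-1}$ for $i\in J_n$.

For $i\in J_n\setminus J_{n+1}$, lift $\sigma_{i,n}$ to $\sigma_i:S\to R$, using smoothness and completeness. For $i\notin J_1$, use any one of these lifts. Then $\sigma=(\sigma_i)$ lifts $\varphi$. ∎

**Proposition 6.** *A bounded subset of $\operatorname{Pic}(U)$ has finite image in $\operatorname{NS}(U)$.*

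*Proof.* Otherwise there is $\mathcal L$ on $U_{R^{\mathbb N}}$ whose members are pairwise distinct in $\operatorname{NS}(U)$. Apply Lemma 5(b) to its pullback to $U_{R'}$, and then Lemma 5(a) to $\mathcal L\otimes\sigma^*\mathcal N^{-1}$. This gives $\mathcal L_i\cong\sigma_i^*\mathcal N$ for infinitely many $i$. Two of these sections meet the same connected component of $\operatorname{Spec}S/\mathfrak mS$, a contradiction. ∎

## 4. Descent of boundedness

A **model** of $U$ is a projective morphism $\pi:Y\to U$ with the following properties.

- It is an isomorphism over $V=U\setminus\Sigma$, where $\Sigma$ is a finite set of closed points of $U$ of depth at least 2.
- The set $\pi^{-1}\Sigma$ is the support of an effective Cartier divisor $E$, with $-E$ relatively ample.

Since $V$ is schematically dense in $Y$, the depth condition gives $\pi_*\mathcal O_Y=\mathcal O_U$.

**Proposition 7.** *Let $(L_i)$ be a family of line bundles on $U$. If $(\pi^*L_i)$ is bounded on a model $Y$, then $(L_i)$ is bounded.*

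*Proof.* Let $\mathcal M$ on $Y_{\mathcal R}$ have members $\pi^*L_i$. We show that $\mathcal M$ is trivial locally over $U_{\mathcal R}$. Then $\mathcal M$ is the pullback of the line bundle $\pi_*\mathcal M$, whose members are the $L_i$ because $\pi_*\mathcal O_Y=\mathcal O_U$.

Let $C$ be the local ring of $U_{\mathcal R}$ at a point over some $\zeta\in\Sigma$. By finite presentation, it suffices to trivialize $\mathcal M$ on $Y_C$. Put $A=R_\zeta$, with residue field $\kappa$, and
$$C'=C\otimes_{A\otimes\mathcal R}A^\Omega,\qquad\bar C=C\otimes_A\kappa,\qquad\bar C'=C'\otimes_A\kappa.$$
Both $C$ and $C'$ are flat over $A$. We have two facts.

1. The map $\bar C\to\bar C'$ is injective. It is a localization of $\kappa\otimes\mathcal R\to\kappa^\Omega$, which is injective by (1).
2. The bundle $\mathcal M$ is trivial on $Y_{C'}$. Its members are trivial on $Y_A$, so it is trivial on $Y_{A^\Omega}$ by Lemma 3.

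Let $W_n=Y_{A/\zeta^nA}$. By Lemma 4, it suffices to trivialize $\mathcal M$ on each $(W_n)_C$. We use induction on $n$.

*The case $n=1$.* The fppf Picard functor of the proper $\kappa$-scheme $W_1$ is a group scheme over $\kappa$ [BLR, 8.2/3]. Its unit section is therefore closed. By the two facts, the $\bar C$-point defined by $\mathcal M$ is zero. So $\mathcal M$ becomes trivial on $W_1$ after a faithfully flat extension of $\bar C$.

By descent, $H^0((W_1)_C,\mathcal M)$ is an invertible module over the semilocal ring $H^0(W_1,\mathcal O)\otimes\bar C$. It is thus free, and a generator trivializes $\mathcal M$.

*The inductive step.* Let $s$ be a trivialization on $(W_n)_C$. Put
$$\Lambda=H^0(W_n,\mathcal O)\otimes_A\kappa,\qquad H=H^1(W_1,\zeta^n\mathcal O/\zeta^{n+1}\mathcal O).$$
Then $\Lambda$ is a finite $\kappa$-algebra and $H$ is a finitely generated $\Lambda$-module. The connecting map $H^0(W_n,\mathcal O)\to H$ is an $A$-linear derivation, so it induces a $\kappa$-derivation $\partial:\Lambda\to H$.

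Let $\omega\in H\otimes\bar C$ be the obstruction to lifting $s$ to $(W_{n+1})_C$. The obstruction to lifting $us$ is $\partial u+u\omega$. Units lift along nilpotent ideals, so it suffices to find a unit $u\in\Lambda\otimes\bar C$ with
$$\partial u+u\omega=0.\tag{2}$$

The map $u\mapsto-u^{-1}\partial u$ is a homomorphism of affine algebraic $\kappa$-groups, from the unit group of $\Lambda$ to the vector group $H$. It is faithfully flat onto a closed subgroup scheme $G\subset H$. By fact 2, $\omega\in G(\bar C')$. By fact 1, $\omega\in G(\bar C)$. Hence (2) has a unit solution $u_0$ over some faithfully flat $\bar C$-algebra $D$.

Let $\Lambda_0=\ker\partial$, a subalgebra of $\Lambda$. The module of all solutions of (2) over $D$ is $u_0(\Lambda_0\otimes D)$. By descent, the solutions over $\bar C$ form an invertible module over the semilocal ring $\Lambda_0\otimes\bar C$. A generator of this module becomes a unit over $D$, so it is a unit. ∎

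## 5. The radical is bounded

Consider the condition

**(F)** $R$ has no associated prime of dimension 1 or 2, and $\operatorname{depth}R_\zeta\ge2$ for every closed point $\zeta$ of $U$.

Under (F), the modules $H^0(U,\mathcal O)$ and $H^1(U,\mathcal O)$ are finitely generated, by (Fin). The same then holds for every line bundle $L$. To see this, use a sequence of vector bundles
$$0\to L\to\mathcal O^r\to\mathcal E\to0,\qquad\mathcal E\subset\mathcal O^s.\tag{3}$$
Being $\mathfrak m$-power torsion, $H^1(U,L)$ has finite length.

Suppose only that all associated primes of $R$ have dimension at least 3. By local duality, the Matlis dual of $H^2_{\mathfrak m}(R)$ has dimension at most 1, and its support contains every closed point of $U$ of depth 1. So there are finitely many such points. Let $V\subset U$ be their complement, and put $R^+=H^0(V,\mathcal O)$. By (Fin), $R^+$ is a finite extension of $R$. It satisfies (F), and $\dim(R^+/R)\le1$.

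**Theorem 8.** *If $R$ satisfies* (F), *or is normal of dimension at most 2, then $\operatorname{rad}\operatorname{Pic}(U)$ is bounded.*

We use induction on $d=\dim R$. The case $d\le1$ is trivial.

### Step 1. Normal rings with $d\le3$

By (CP), choose a resolution $X\to\operatorname{Spec}R$ and a blow-up $Y\to\operatorname{Spec}R$ that dominates it and is centred in the singular locus. Then $Y_U\to U$ is a model.

Let $P=\operatorname{rad}\operatorname{Pic}(X)$. Since $X$ is regular, $\operatorname{Pic}(X)\to\operatorname{Pic}(X_U)$ is surjective. By Lemma 1, the cokernel of $P\to\operatorname{Pic}(X_U)$ is finitely generated. Hence a subgroup of finite index in $\operatorname{rad}\operatorname{Pic}(U)$ pulls back into the image of $P$.

The pullbacks to $Y$ of elements of $P$ have degree zero on every curve in the closed fibre. By Proposition 7, it suffices to show that any family $(M_i)$ on $Y$ with this property is bounded.

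By (K), all $M_i^{\pm1}(n)$ are globally generated for one fixed $n$. Since $k$ is infinite, each is generated by $r$ sections, where $r-1$ is the dimension of the closed fibre. These sections give maps
$$e_i:\mathcal O(-n)^r\twoheadrightarrow M_i\hookrightarrow\mathcal O(n)^r.$$
Their entries lie in the finitely generated module $H^0(Y,\mathcal O(2n))$. By (1), they assemble to a matrix $e$ on $Y_{\mathcal R}$ with vanishing $2\times2$ minors.

We claim that $e$ vanishes nowhere. The image of its zero locus in $\operatorname{Spec}\mathcal R$ is closed and constructible. If it is nonempty, it meets $\operatorname{Spec}k^\Omega$, because $\mathfrak m\mathcal R$ lies in the Jacobson radical. Every constructible subset of $\operatorname{Spec}k^\Omega$ is defined by an idempotent, so a nonempty one contains a coordinate point $i$. This is impossible, since $e_i$ vanishes nowhere.

The image of $e$ is therefore a line bundle with members $M_i$.

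### Step 2. Normal rings with $d\ge4$

Choose $0\ne f\in\mathfrak m$ with $R[1/f]$ regular. Put $R_n=R/f^n$ and $U_n=U_{R_n}$. All associated primes of $R_n$ have dimension $d-1\ge3$.

The closed points of $U_n$ of depth 1 do not depend on $n$. Let $V$ be their complement in $U$. Then
$$R_n^+=H^0(V,\mathcal O/f^n),\qquad R_n^+/R_n=H^1(V,\mathcal O)[f^n].$$
The transition maps on these quotients are multiplication by $f$.

The module $H^1(V,\mathcal O)$ is finitely generated by (Fin), and it is supported in $V(f)$. The Matlis dual of $H^2(U,\mathcal O)=H^3_{\mathfrak m}(R)$ is also supported in $V(f)$, since $3<d$ and $R[1/f]$ is regular. Choose $c$ such that $f^c$ kills both modules. Then reduction factors through ring maps
$$R_{n+c}\to R_{n+c}^+\to R_n.\tag{4}$$

**(i)** *The family $\operatorname{rad}\operatorname{Pic}(U)$ is bounded on each $U_n$.*

This follows from (4) and the inductive hypothesis for $R_{n+c}^+$.

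**(ii)** *The map $\operatorname{Pic}(U)\to\operatorname{Pic}(U_n)$ is injective for some $n$.*

Let $h$ be the length of $H^1(U,\mathcal O)$, and take $n=h+1+c$. Since $f^c$ kills $H^2(U,\mathcal O)$, the image of $H^1(U_n,\mathcal O)\to H^1(U_{h+1},\mathcal O)$ lies in the image of $H^1(U,\mathcal O)$. So it has length at most $h$.

Let $L$ be trivial on $U_n$, and put $H=H^1(U,L)$. Then $H/f^{h+1}H$ embeds in that image. By Nakayama's lemma, $f^hH=0$.

Take a trivialization on $U_n$. The obstruction to lifting its restriction to $U_1$ to a section on $U$ lies in $f^{n-1}H=0$. The same applies to the inverse trivialization of $L^{-1}$. The product of the two lifts is an element of $R$ congruent to 1 modulo $f$. Hence $L$ is trivial.

**(iii)** *Every compatible system of line bundles $M_n$ on the $U_n$ comes from a line bundle on $U$.*

Let $C^\bullet$ be the inverse limit of their Čech complexes for a finite affine cover of $U$. Its terms are $f$-adically complete and $f$-torsion free. The module $H^1(C^\bullet)/f$ embeds in the image of
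$$H^1(U_{1+c},M_{1+c})\to H^1(U_1,M_1).$$
This image has finite length, by (4) and condition (F) for $R_{1+c}^+$.

The module $H^1(C^\bullet)$ is derived $f$-complete. By the derived Nakayama lemma [St, Tag 0G1U], it is finitely generated. Its support meets $V(f)$ only in $\mathfrak m$, so $H^1(C^\bullet)[f]$ has finite length. This last module is the cokernel of
$$\varprojlim H^0(U_n,M_n)\to H^0(U_1,M_1).$$

It follows that finitely many compatible sections $s_a$ generate all the $M_n$. Likewise, compatible sections $t_b$ generate all the $M_n^{-1}$. Since $R_n\subset H^0(U_n,\mathcal O)\subset R_n^+$, (4) gives $\varprojlim H^0(U_n,\mathcal O)=R$.

So $(s_at_b)$ is a matrix over $R$ with vanishing $2\times2$ minors. Its image is a line bundle on a neighbourhood of $U_1$ that induces the $M_n$. This bundle extends to $U$ by taking the closure of a divisor, because $U\setminus U_1$ is regular. This proves (iii).

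Now suppose that $\operatorname{rad}\operatorname{Pic}(U)$ is unbounded. Choose elements $L_i\notin\mathcal B_i$ of it, for $i\in\mathbb N$. By (i), there are bundles $\mathcal M_n$ on $(U_n)_{\mathcal R}$ with members $L_i|_{U_n}$. By Lemma 3, they form a compatible system.

By (P), $R'$ is normal of dimension $d$ and $R'[1/f]$ is regular. So (iii) applies to $R'$, and the pullbacks of the $\mathcal M_n$ come from a line bundle on $U_{R'}$. By Lemma 5(b), that bundle is the pullback of some $\mathcal L$ on $U_{\mathcal R}$.

Take $n$ as in (ii). Lemma 5(a) for $R_n$ gives $\mathcal L_i|_{U_n}\cong L_i|_{U_n}$ for almost all $i$. Hence $\mathcal L_i\cong L_i$ for infinitely many $i$. But all the $\mathcal L_i$ lie in one $\mathcal B_N$, a contradiction.

### A construction for Steps 3 and 4

Let $R$ satisfy (F), let $D$ be a quotient of $R$, and let $D\subset D^\dagger$ be a finite extension with $\dim(D^\dagger/D)\le1$. Let $J\subset R$ be the preimage of the conductor. The blow-up $\pi:Y\to U$ of $J$ is a model, with $V=U\setminus V(J)$. Let $j:V\to Y$ be the inclusion. Then
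$$\text{the image of }\mathcal O_Y\text{ in }j_*(D|_V)\text{ contains the image of }D^\dagger.\tag{5}$$
Indeed, work on the chart where $c\in J$ generates $J\mathcal O_Y$. An element $y\in D^\dagger$ is the image of $c'/c$, where $c'\in J$ lifts $cy$.

In both steps, $(L_i)$ denotes the family $\operatorname{rad}\operatorname{Pic}(U)$.

### Step 3. Reduced rings satisfying (F)

The theorem holds for the normalization $\tilde R$ by Steps 1 and 2. By Noetherian induction, we may assume it for every ring satisfying (F) that lies in $\tilde R$ and strictly contains $R$.

If $\tilde R/R$ has finite length, there is nothing to prove. Otherwise choose an associated prime $\mathfrak q\ne\mathfrak m$ of $\tilde R/R$. The depth condition in (F) shows that $\tilde R/R$ has no associated prime of dimension 1. So $D=R/\mathfrak q$ satisfies $2\le\dim D<d$.

Put $R_1=\{y\in\tilde R:\mathfrak qy\subset R\}$. By lying over, $\mathfrak qR_1\subset R\cap\mathfrak q\tilde R=\mathfrak q$. Thus $R_1$ is a ring that strictly contains $R$ and has $\mathfrak q$ as an ideal.

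The module $\tilde R/R_1$ embeds in $\operatorname{Hom}_R(\mathfrak q,\tilde R/R)$, so it has no associated prime of dimension 1. Therefore $R_1$ satisfies (F), and $(L_i)$ is bounded on $U_{R_1}$.

Let $D^\dagger$ be the normalization of $D$ if $\dim D=2$, and $D^+$ otherwise. By induction on $d$, the family is bounded on $U_{D^\dagger}$. Choose bundles $\mathcal L'$ and $\mathcal L''$ over $\mathcal R$ that witness boundedness on $U_{R_1}$ and $U_{D^\dagger}$. Fix identifications of their members with the pullbacks of the $L_i$.

Let $G$ be the quotient of $R_1\otimes_RD^\dagger$ by its largest submodule of dimension at most 1, which is an ideal. By Lemma 3, the chosen identifications assemble to an isomorphism $\mathcal L'\cong\mathcal L''$ on $(U_G)_{\mathcal R}$.

Apply the construction above to $D\subset D^\dagger$. Inside $j_*(R_1|_V)$, define
$$\mathcal A_1=\operatorname{im}(R_1\otimes\mathcal O_Y),\qquad\mathcal A=\mathcal A_1\cap j_*\mathcal O_V,\qquad\mathcal Q=\mathcal A_1\cap j_*(\mathfrak q|_V).$$
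Then $\mathcal A\subset\mathcal A_1$ are coherent algebras with common ideal $\mathcal Q$, and $Y'=\operatorname{Spec}_Y\mathcal A$ is a model.

By (5), $\mathcal A/\mathcal Q$ is a $D^\dagger$-algebra. So $R_1\otimes D^\dagger$ maps to
$$\mathcal A_1/\mathcal Q\subset j_*\big((R_1/\mathfrak q)|_V\big).$$
This map factors through $G$, because $R_1/\mathfrak q$ has no associated prime of dimension 1.

Pull $\mathcal L'$ back to $\mathcal A_1\otimes\mathcal R$, pull $\mathcal L''$ back to $(\mathcal A/\mathcal Q)\otimes\mathcal R$, and pull their isomorphism back to $(\mathcal A_1/\mathcal Q)\otimes\mathcal R$. Since $\mathcal R$ is flat, (M) glues these data to a line bundle on $Y'_{\mathcal R}$. Its $i$-th member has the same patching data as the pullback of $L_i$. Proposition 7 now shows that $(L_i)$ is bounded.

### Step 4. All rings satisfying (F)

We may divide $R$ by $H^0_{\mathfrak m}(R)$, so that all associated primes have dimension at least 3. We use induction on the nilpotency index of the nilradical $\mathfrak n$, and assume $\mathfrak n\ne0$.

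Put $I=\mathfrak n\cap\operatorname{Ann}\mathfrak n$ and $D=R/I$. Then $I^2=0$. Since $D$ embeds in $R/\mathfrak n\times\operatorname{End}_R(\mathfrak n)$, its associated primes have dimension at least 3. The ring $D^+$ has smaller nilpotency index than $R$, so $(L_i)$ is bounded on $U_{D^+}$.

Apply the construction to $D\subset D^+$, and put $\mathcal I=\mathcal O_Y\cap j_*(I|_V)$. Then $\mathcal I^2=0$ and $\pi_*\mathcal I=I|_U$. By (5), the subscheme $Y_0$ defined by $\mathcal I$ maps to $U_{D^+}$. So there is a bundle on $(Y_0)_{\mathcal R}$ with members $L_i|_{Y_0}$.

The obstruction to lifting this bundle lies in
$$H^2(Y,\mathcal I)\otimes\mathcal R\subset H^2(Y,\mathcal I)^\Omega.$$
It vanishes, because each member lifts. Let $\mathcal M$ be a lift to $Y_{\mathcal R}$. Then
$$\pi^*L_i\cong\mathcal M_i\otimes\exp\alpha_i,\qquad\alpha_i\in H:=H^1(Y,\mathcal I).$$

*Claim. For large $a$, the image of $H$ in $H^1(Y,\mathcal I(aE))$ is finitely generated over $R$.*

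The Leray spectral sequence gives
$$0\to H^1(U,I)\to H\to Q:=\bigoplus_{\zeta\in\Sigma}(R^1\pi_*\mathcal I)_\zeta .$$
The module $H^1(U,I)$ has finite length, since $H^0(U,D)$ and $H^1(U,\mathcal O)$ are finitely generated. The module $Q$ has finite length over the semilocalization $R_\Sigma$. Hence $H$ is killed by an ideal $\mathfrak a$ whose zero set is $Z=\Sigma\cup\{\mathfrak m\}$.

The image of $H$ in $H^1(V,I)=H^2_Z(I)$ therefore lies in $\operatorname{Hom}(R/\mathfrak a,H^2_Z(I))$. We have $H^0_Z(I)=0$, and $H^1_Z(I)$ is finitely generated by (Fin). The spectral sequence
$$\operatorname{Ext}^p(R/\mathfrak a,H^q_Z(I))\Rightarrow\operatorname{Ext}^{p+q}(R/\mathfrak a,I)$$
then shows that this Hom module is finitely generated.

Since $H^1(V,I)=\varinjlim H^1(Y,\mathcal I(aE))$, it remains to show that the kernels $K_a$ of $H\to H^1(Y,\mathcal I(aE))$ stabilize. Each $K_a$ is the image of the $R_\Sigma$-module $H^0(Y,\mathcal I(aE)/\mathcal I)$. So the images of the $K_a$ in $Q$ are $R_\Sigma$-submodules, and they stabilize. The intersections $K_a\cap H^1(U,I)$ stabilize too. This proves the claim.

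Fix such an $a$. The sheaf $\mathcal O_Y+\mathcal I(aE)\subset j_*\mathcal O_V$ is a coherent algebra in which $\mathcal I(aE)$ is a square-zero ideal. Its relative spectrum $Y'$ is a model.

By the claim and (1), the images of the $\alpha_i$ assemble to a class $\alpha$ over $\mathcal R$. The members of $\mathcal M\otimes\exp\alpha$ on $Y'_{\mathcal R}$ are the pullbacks of the $L_i$. Proposition 7 completes the proof of Theorem 8. ∎

## 6. Proof of Theorem A

Let $I$ be the ideal of nilpotent elements $x$ with $\dim Rx\le2$, and put $R_0=R/I$. Let $\mathfrak t$ be the largest ideal of $R_0$ whose dimension as a module is at most 2. It contains no nonzero nilpotent. Put
$$R^\dagger=(R_0/\mathfrak t)^+\times\prod_{\mathfrak p}\widetilde{R/\mathfrak p},$$
where $\mathfrak p$ runs over the minimal primes of dimension at most 2, and the tilde denotes normalization.

The map $R_0\to R^\dagger$ is finite. It is injective, because its kernel consists of nilpotent elements of $\mathfrak t$. It is surjective at every prime of dimension at least 2. Let $\mathfrak c$ be its conductor.

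Then $U_{R^\dagger/\mathfrak c}=\operatorname{Spec}\Lambda$ for an Artinian ring $\Lambda$. The residue fields of $\Lambda$ are the fraction fields of discrete valuation rings $O_1,\dots,O_r$ that are finite over $R$.

Since $\dim I\le2$, we have $H^2(U,I^n/I^{n+1})=0$ for $n\ge1$. Hence, for every flat $R$-algebra $C$,
$$\text{every line bundle on }(U_{R/I^n})_C\text{ lifts to }U_C.\tag{6}$$

Let $K$ be the kernel of $\operatorname{Pic}(U)\to\operatorname{Pic}(U_{R^\dagger})$.

**(a)** *There is a bounded set $\mathcal B$ with $\operatorname{rad}\operatorname{Pic}(U)\subset\mathcal B\cdot K$.*

By Theorem 8, the pullbacks of the elements of the radical are the members of a bundle $\mathcal L^\dagger$ on $(U_{R^\dagger})_{\mathcal R}$.

Every line bundle on $\Lambda\otimes\mathcal R$ is trivial. Indeed, this can be checked modulo the nilradical of $\Lambda$, hence on each $U_C$ with $C=O_j^\Omega$. Over $O_j^\Omega$, a matrix as in Lemma 2 factors coordinate by coordinate as a column times a row. Its image is therefore trivial.

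By (M), we can glue $\mathcal L^\dagger$ to the trivial bundle over $R_0/\mathfrak c$. By (6), the result lifts to $U_{\mathcal R}$. Take $\mathcal B$ to be the set of members of this lift.

**(b)** *The image of $K$ in $\operatorname{NS}(U)$ is finitely generated.*

By (M), the restriction to $U_{R_0}$ of any $L\in K$ is obtained by gluing trivial bundles along a unit $u\in\Lambda^\times$. Let $K_0\subset K$ be the subgroup for which $u$ can be chosen with all $r$ valuations zero. Then $K/K_0$ is a subquotient of $\mathbb Z^r$. It suffices to show that $K_0\subset\operatorname{Pic}^0(U)$.

For such a $u$, both $u$ and $u^{-1}$ are integral over $R$. So $F=R[u,u^{-1}]\subset\Lambda$ is finite over $R$. The zero locus of
$$w=1+z(u-1)\in F[z]$$
has closed image in $\mathbb A^1_R$, and this image misses the sections $z=0$ and $z=1$. Choose an affine open $\operatorname{Spec}S$ in its complement that contains both sections. Its closed fibre is connected.

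Glue trivial bundles along $w$, and lift the result to $U_S$ by (6). This gives an element of $\operatorname{Pic}^0(U)$ that agrees with $L$ on $U_{R_0}$. So we may assume that $L$ is trivial on $U_{R/I}$.

If $L$ is trivial on $U_{R/I^n}$, then on $U_{R/I^{n+1}}$ it has the form $\exp\alpha$. Lift $\exp(z\alpha)$ to $U_{R[z]}$ by (6). This gives an element of $\operatorname{Pic}^0(U)$ that agrees with $L$ on $U_{R/I^{n+1}}$. Since $I$ is nilpotent, repeating this step gives $L\in\operatorname{Pic}^0(U)$.

By (a), (b) and Proposition 6, the image of $\operatorname{rad}\operatorname{Pic}(U)$ in $\operatorname{NS}(U)$ is finitely generated. By Lemma 1, so is $\operatorname{Pic}(U)/\operatorname{rad}\operatorname{Pic}(U)$. Theorem A follows. ∎

## 7. Consequences

### Proof of Theorem B

Boutot's scheme $\mathbf P$ is locally of finite type over $k$. It represents the étale sheafification of $A\mapsto\operatorname{Pic}(U_{(R\otimes_kA)^h})$, where $h$ denotes henselization along $\mathfrak m$.

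Elkik's theorem [El, Théorème 3] concerns a Noetherian ring that is henselian along an ideal. It says that finitely generated modules over the completion that are locally free off the ideal descend to the ring. Since the depth is at least 2, it follows that for $A$ of finite type we may replace henselization by completion without changing the Picard group. So we may assume that $R$ is complete. Then $\mathbf P(k)=\operatorname{Pic}(U)$.

By Theorem A, it suffices to show that $\operatorname{Pic}^0(U)\subset\mathbf P^0(k)$. Take $S,\mathcal L,\sigma_0,\sigma_1$ as in the definition of $\operatorname{Pic}^0(U)$. Replacing $S$ by $S[z]$, with $\sigma_j(z)=j$, we may assume that the closed points $t_0,t_1$ of the two sections are distinct.

Put $S_0=S/\mathfrak mS$, and let $\hat S$ be the $\mathfrak m$-adic completion of $S$. The map
$$\hat S\to S_0\times_{k\times k}(R\times R)$$
is surjective, with kernel contained in $\mathfrak m\hat S$. Since $S_0$ is smooth over $k$, the map $a\mapsto(a;a(t_0),a(t_1))$ lifts to $S_0\to\hat S$.

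By flatness, this lift identifies $\hat S$ with the completion of $R\otimes_kS_0$, and $\sigma_j$ with evaluation at $t_j$. So $\mathcal L$ defines a morphism $\operatorname{Spec}S_0\to\mathbf P$ sending $t_j$ to $\sigma_j^*\mathcal L$. These two points therefore lie in the same component.

The statement about $\operatorname{NS}^{\rm loc}(x,X)$ follows by extending the ground field to its algebraic closure. The hypothesis on $H^2_{\mathfrak m}$ holds by (Fin). ∎

**Lemma 9.** *Let $B$ be a Noetherian local ring, $\mathfrak a$ a proper ideal, and $V=\operatorname{Spec}B\setminus V(\mathfrak a)$.*

(a) *If $\operatorname{grade}(\mathfrak a,B)\ge2$ and $B\to B'$ is flat and local, then $\operatorname{Pic}(V)\to\operatorname{Pic}(V_{B'})$ is injective.*

(b) *Let $f$ be a nonzerodivisor in the maximal ideal. If $\mathfrak a$ has grade at least 3 on both $B$ and $B/f$, then $\operatorname{Pic}(V)\to\operatorname{Pic}(V_{B/f})$ is injective.*

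*Proof.* (a) A line bundle $L$ is trivial if and only if $H^0(V,L)$ is free of rank one. This can be checked after a flat local extension.

(b) We have $H^0(V,\mathcal O)=B$ and $H^1(V,\mathcal O)=0$, and likewise for $B/f$. By (3), $H^1(V,L)$ is finitely generated. If $L$ is trivial modulo $f$, then $f$ acts surjectively on $H^1(V,L)$, so this module vanishes.

Thus a trivialization modulo $f$ lifts to a section of $L$, and its inverse lifts to a section of $L^{-1}$. The product of these sections lies in $1+fB$, so $L$ is trivial. ∎

### Proof of Theorem C

There is a flat local extension of $R$ that is complete and Noetherian, has algebraically closed residue field, and has maximal ideal generated by $\mathfrak m$ [EGA, $0_{\rm III}$, 10.3.1]. It has the same depth as $R$. By Lemma 9(a), we may replace $R$ by it. By Theorem A, it then suffices to prove that $\operatorname{Pic}^0(U)=0$.

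Take $S,\mathcal L,\sigma_0,\sigma_1$ as in the definition. Let $B_j$ be the local ring of $S$ at the closed point of $\sigma_j$. The kernel of $B_j\to R$ is generated by a regular sequence whose successive quotients are flat over $R$. The ideal $\mathfrak m$ has grade at least 3 on each quotient. Repeated use of Lemma 9(b) shows that $\mathcal L\cong\sigma_j^*\mathcal L$ on $U_{B_j}$.

The connected component of $\operatorname{Spec}S/\mathfrak mS$ met by the two sections is smooth, hence irreducible. Let $\eta$ be its generic point. Then $\sigma_0^*\mathcal L$ and $\sigma_1^*\mathcal L$ become isomorphic on $U_{S_\eta}$. By Lemma 9(a), they are isomorphic. ∎

### Proof of Theorem D

For any Cohen–Macaulay local ring $R$ of dimension $d\ge3$, put
$$\Gamma(R)=\varinjlim_Z\operatorname{Pic}(\operatorname{Spec}R\setminus Z),$$
where $Z$ runs over the nonempty closed subsets of codimension at least 3. The transition maps are injective, by depth.

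We show by induction on $d$ that $\Gamma(R)$ is finitely generated. For $d=3$ this is Theorem C.

For $d\ge4$, let $x_1,\dots,x_n$ generate $\mathfrak m$, and put
$$B=R[t_1,\dots,t_n]_{\mathfrak m[t]},\qquad f=\sum_jt_jx_j.$$
For every prime $\mathfrak p\ne\mathfrak m$ of $R$, we have $f\notin\mathfrak pB$. So $f$ is a nonzerodivisor, and $B/f$ is Cohen–Macaulay of dimension $d-1$.

For the same reason, if $\dim Z\le d-3$, then $\dim Z_{B/f}\le d-4$. So $Z_{B/f}$ again has codimension at least 3. Lemma 9 gives an injection $\Gamma(R)\to\Gamma(B/f)$, which completes the induction.

Now let $R$ be as in Theorem D. The equivalence is trivial for $d\le2$. For $d\ge3$,
$$\Gamma(R)=\ker\Big(\operatorname{Cl}(R)\to\prod_{\operatorname{ht}\mathfrak p=2}\operatorname{Cl}(R_{\mathfrak p})\Big).$$
Only finitely many factors are nonzero, since the singular locus is closed of codimension at least 2. Each map $\operatorname{Cl}(R)\to\operatorname{Cl}(R_{\mathfrak p})$ is surjective. This proves the equivalence.

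Two-dimensional rational singularities have finite class groups [Li, Proposition 17.1]. Excellent $F$-rational local rings are normal and Cohen–Macaulay, and their localizations are $F$-rational [HH]. These localizations are pseudo-rational [Sm], hence rational in dimension 2. This proves the last assertion. ∎

Since $F$-finite rings are excellent and strongly $F$-regular rings are $F$-rational, both parts of Polstra's question have a positive answer.

A second use of Milne's argument gives a global statement.

**Corollary 10.** *Let $X$ be a normal Cohen–Macaulay scheme of finite type over an excellent local ring, with rational singularities in codimension 2. Then the group of Weil divisors modulo $\mathbb Q$-Cartier divisors is free of finite rank, and the $\mathbb Q$-factorial locus of $X$ is open.*

*Proof.* The group is torsion free, and it injects into its analogue over the strict henselization of the base. The hypotheses are preserved by this base change. So, to prove finite generation, we may assume that the base is strictly henselian.

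Lemma 1 applies to $\operatorname{Cl}(X)=\operatorname{Pic}(X_{\rm reg})$. By Theorem D, every element of its radical is torsion in every local class group, hence $\mathbb Q$-Cartier. This proves the first claim.

The $\mathbb Q$-factorial locus is the intersection of the open sets on which finitely many generators are $\mathbb Q$-Cartier. ∎

## References

- [An] M. André, *Localisation de la lissité formelle*, Manuscripta Math. 13 (1974).
- [BdJ] B. Bhatt, A. J. de Jong, *Lefschetz for local Picard groups*, arXiv:1302.3189.
- [BLR] S. Bosch, W. Lütkebohmert, M. Raynaud, *Néron Models*, Springer, 1990.
- [Bo] J.-F. Boutot, *Schéma de Picard local*, Lecture Notes in Math. 632, 1978.
- [CLMST] H. Cai, S. Lee, L. Ma, K. Schwede, K. Tucker, *Perfectoid signature, perfectoid Hilbert–Kunz multiplicity, and an application to local fundamental groups*.
- [CP] V. Cossart, O. Piltant, *Resolution of singularities of arithmetical threefolds*, J. Algebra 529 (2019).
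- [CS] J. Carvajal-Rojas, A. Stäbler, *On the local étale fundamental group of KLT threefold singularities*, with an appendix by J. Kollár, arXiv:2004.07628.
- [DT] H. Dao, S. Takagi, *On the relationship between depth and cohomological dimension*, arXiv:1502.06077.
- [EGA] A. Grothendieck, J. Dieudonné, *Éléments de géométrie algébrique*.
- [El] R. Elkik, *Solutions d'équations à coefficients dans un anneau hensélien*, Ann. Sci. ENS 6 (1973).
- [HH] M. Hochster, C. Huneke, *F-regularity, test elements, and smooth base change*, Trans. AMS 346 (1994).
- [ILO] L. Illusie, Y. Laszlo, F. Orgogozo (eds.), *Travaux de Gabber sur l'uniformisation locale et la cohomologie étale des schémas quasi-excellents*, Astérisque 363–364 (2014).
- [Ka] Y. Kawamata, *Crepant blowing-up of 3-dimensional canonical singularities and its application to degenerations of surfaces*, Ann. of Math. 127 (1988).
- [Ke] D. Keeler, *Ample filters of invertible sheaves*, J. Algebra 259 (2003).
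- [Ko] J. Kollár, *Maps between local Picard groups*, arXiv:1407.5108.
- [Li] J. Lipman, *Rational singularities, with applications to algebraic surfaces and unique factorization*, Publ. Math. IHÉS 36 (1969).
- [Mi] J. S. Milne, *Addendum to: Values of zeta functions of varieties over finite fields*, version of October 1, 2013.
- [Mr] J. Milnor, *Introduction to Algebraic K-Theory*, Princeton, 1971.
- [Pol] T. Polstra, *A theorem about maximal Cohen–Macaulay modules*, arXiv:2002.04661.
- [Pop] D. Popescu, *General Néron desingularization and approximation*, Nagoya Math. J. 104 (1986).
- [RG] M. Raynaud, L. Gruson, *Critères de platitude et de projectivité*, Invent. Math. 13 (1971).
- [Sc] H. Schoutens, *The Use of Ultraproducts in Commutative Algebra*, Lecture Notes in Math. 1999, 2010.
- [SGA2] A. Grothendieck, *Cohomologie locale des faisceaux cohérents et théorèmes de Lefschetz locaux et globaux*.
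- [SGA6] P. Berthelot, A. Grothendieck, L. Illusie, *Théorie des intersections et théorème de Riemann–Roch*.
- [Sm] K. E. Smith, *F-rational rings have rational singularities*, Amer. J. Math. 119 (1997).
- [St] *The Stacks Project*.
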